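\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{remark}{Remark}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bxi}{\boldsymbol{\xi}}

\title{Eventual Smoothness of the Free Boundary for Porous Medium Flow with Fractional Pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on the line, every compactly supported solution of the porous medium equation with fractional pressure $(-\Delta)^{-s}u$ becomes smooth up to its free boundary, after a time that depends only on $s$, the mass, and the diameter of the initial support. From then on the support is one interval with $C^\infty$ endpoints, the solution has the optimal regularity $C^{1-s}$, and it matches the Barenblatt profile on that interval with relative error $O(1/t)$. This holds for every $s\in(0,1)$ and for measures as initial data. To our knowledge it is the first smoothness result for this free boundary with general data and $s\neq 1/2$.
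\end{abstract}

\section{Introduction}

Let $s\in(0,1)$. Throughout the paper we write
\begin{equation}
\sigma=1-s,\qquad a=2\sigma,\qquad b=1+a=3-2s,\qquad \beta=\frac1{1+\sigma}.
\end{equation}
The fractional pressure of a density $u\geq0$ on $\R$ is $p=(-\Delta)^{-s}u$. Darcy's law assigns to it the velocity
\begin{equation}\label{e:darcy}
v=-\partial_xp=P.V.\int_\R F(x-y)u(y)\,dy,\qquad F(z)=c_s\,\mathrm{sgn}(z)|z|^{-a},
\end{equation}
where $c_s>0$ is the constant for which $\partial_x(F*u)=(-\Delta)^\sigma u$. We study the regularity of the resulting flow
\begin{equation}\label{e:main}
\partial_tu=\partial_x\left(u\,\partial_x(-\Delta)^{-s}u\right),\qquad\text{that is,}\qquad \partial_tu+\partial_x(uv)=0.
\end{equation}
The mass is conserved, and after a change of the time unit we may take it to be $1$. The equation is invariant under translations and under the scaling $u\mapsto\kappa^{-1}u(t/\kappa^b,x/\kappa)$. Each compactly supported probability measure is the initial datum of exactly one weak solution; the definition and a proof are in the appendix.

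The diffusion in \eqref{e:main} degenerates where $u$ vanishes. As a result, compact supports stay compact and there is a free boundary. The model example comes from Getoor's identity \cite{Ge},
\begin{equation}\label{e:getoor}
(-\Delta)^\sigma\big((x-x_-)(x_+-x)\big)_+^\sigma=\Gamma(b)\qquad\text{in }(x_-,x_+).
\end{equation}
It shows that \eqref{e:main} has the Barenblatt solution
\begin{equation}
U(t,x)=t^{-1/b}\rho(t^{-1/b}x),\qquad \rho(\xi)=\frac{(\ell^2-\xi^2)_+^\sigma}{\Gamma(b+1)},
\end{equation}
where $\ell=\ell(s)$ is fixed by $\int\rho=1$. On the support of $U$ the velocity is $x/(bt)$.

A general solution can look very different from $U$. Its support may have infinitely many components, and the density may vanish at any rate at their endpoints. We show that all of this disappears in finite time.

\begin{theorem}\label{t:main}
Let $s\in(0,1)$. Let $\mu_0$ be a probability measure with mean zero, supported in an interval of length $R>0$, and let $u$ be the weak solution of \eqref{e:main} with initial datum $\mu_0$. There is a constant $C(s)$ such that the following holds for $t>T:=C(s)R^{3-2s}$.
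\begin{enumerate}
\item The support of $u(t,\cdot)$ is an interval $[x_-(t),x_+(t)]$, with $x_\pm\in C^\infty((T,\infty))$. On this interval
\begin{equation}\label{e:Hdef}
u(t,x)=H(t,x)\big((x-x_-(t))(x_+(t)-x)\big)^{1-s}.
\end{equation}
The functions $H$ and $v$ are $C^\infty$ on $\{t>T,\ x_-(t)\le x\le x_+(t)\}$, and $x_\pm'(t)=v(t,x_\pm(t))$.
\item We have
\begin{equation}\label{e:mainbounds}
\ell\,t^{1/b}\le\pm x_\pm(t)\le\ell\,(t+T)^{1/b},\qquad \frac1{t+T}\le\Gamma(b+1)H\le\frac1t.
\end{equation}
\item The pressure is uniformly concave on the support, with
\begin{equation}\label{e:concave}
\frac1{b(t+T)}\le\partial_xv=-\partial_x^2p\le\frac1{bt}.
\end{equation}
\end{enumerate}
\end{theorem}

The measure $\mu_0$ may have atoms or be carried by a Cantor set, and $T$ sees nothing of it but the diameter of its support. Some waiting time is necessary, because separate components need time to meet, and the power of $R$ is then dictated by scaling. The solutions $U(t+\tau,x)$ show that the relative errors $T/t$ in \eqref{e:mainbounds} and \eqref{e:concave} have the right order. From \eqref{e:Hdef} and \eqref{e:mainbounds} we read off the optimal regularity and a global Harnack principle.

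\begin{corollary}\label{c:harnack}
For $t>T$, the function $u(t,\cdot)$ belongs to $C^{1-s}(\R)$ and to no H\"older space with a larger exponent. Moreover,
\begin{equation}
\frac t{t+T}\,U(t,x)\le u(t,x)\le\frac{t+T}t\,U(t+T,x)\qquad\text{for all }x\in\R.
\end{equation}
\end{corollary}

The restriction on $t$ is needed here too. For $s=1/2$, the density can form a cube root cusp at the moment two components merge; see \cite{Bi}.

\begin{remark}(Scope)
The upper bound in \eqref{e:concave} is a sharp estimate of Aronson--B\'enilan type, and in Lagrangian form it holds for all $t>0$; see Lemma \ref{l:onesided}. We do not describe the free boundary before time $T$. Our argument uses the order of the real line, and we make no claim in higher dimensions.
\end{remark}

\subsection{Background}

Equation \eqref{e:main} was proposed in every dimension by Caffarelli and V\'azquez \cite{CV1}. They constructed weak solutions, proved finite speed of propagation, and showed that the usual comparison principle fails. In one dimension it also models dislocation densities. In that setting Biler, Karch and Monneau \cite{BKM} studied the primitive of $u$ as a viscosity solution and found the self-similar solution. The explicit profiles in all dimensions are in \cite{BIK}, and the gradient flow structure is developed in \cite{CFP,LMS}.

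Solutions are bounded and H\"older continuous for positive times, with a small and inexplicit exponent \cite{CSV,CV3}. They converge to the Barenblatt solution \cite{BKM,CV2}, and in one dimension there are rates in entropy, Wasserstein distance and Lebesgue norms \cite{CHSV}. These results do not exclude small holes near the edge of the support, and they do not give the rate at which $u$ vanishes there. The optimal regularity of solutions and the regularity of the free boundary are among the open problems in V\'azquez's survey \cite{Va}. Theorem \ref{t:main} answers both on the line, after the waiting time.

The difficulty comes from the vacuum. Smooth, strictly positive periodic solutions stay smooth, as a special case of results on the Euler alignment system \cite{DKRT,ST}. Smooth solutions that touch zero can lose regularity in finite time \cite{Ta}.

Two cases were understood before. For $s=0$, \eqref{e:main} is the classical porous medium equation. There, eventual smoothness and concavity on the line are due to Aronson and V\'azquez \cite{AV}; see \cite{An} for analyticity and \cite{KKV} for higher dimensions. For $s=1/2$, the flow is free convolution with a semicircle law, and it can be solved through the complex Burgers equation. Connectedness of the support and the square root behavior at its ends then follow from the complex analytic methods of Bercovici--Voiculescu \cite{BV} and Biane \cite{Bi}. We know of no such formula for other $s$.

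\subsection{Argument Outline}

The main idea comes from Cameron's work on fractional mean curvature flow \cite{Cam}. It builds on Kiselev's proof of eventual regularity for active scalars \cite{Ki}, and on the breakthrough argument of \cite{KNV}. One propagates a modulus of continuity with a positive value $\delta(t)$ at the origin, so that it makes sense for a multivalued object. At a first touching pair, the nonlocal interaction gives a strict gain, and this lets $\delta(t)$ reach zero in finite time.

Our multivalued object is the inverse of the distribution function of $u$. A hole in the support is a jump of this inverse, and $\delta(t)$ bounds the length of every hole. Two changes to the method are needed. First, the equation for the inverse is not translation invariant, because mass runs out at the two edges. We therefore build the modulus from a second solution, and get the gain from the convexity of $F$. Second, we make the estimate linear in the size of the initial jump. It can then be applied twice. Comparing $u$ with $U$ closes the holes, and comparing $u$ with its own infinitesimal rescaling bounds $\partial_xv$. The use of rescalings in this way goes back to B\'enilan and Crandall \cite{BC}.

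Section 2 defines the moduli and a particle approximation of the flow. In Sections 3 to 5 we close the jump for particles, where every computation is classical. Section 6 transfers this to weak solutions and derives the two Lipschitz bounds. Section 7 upgrades them to smoothness, using energy estimates in time and linear elliptic theory in space. In Sections 2 to 6, the constants $c$ and $C$ depend only on $s$.

\section{Moduli of Continuity for Measures}

We regard $\rho$ as a probability measure on $I=(-\ell,\ell)$, and put $m(\xi)=\int_{-\ell}^\xi\rho$. Note that
\begin{equation}\label{e:mass}
\rho([\xi-r,\xi+r])\geq c_1r^{1+\sigma}\qquad\text{for }|\xi|\le\ell,\ 0<r\le1,
\end{equation}
with $c_1=c_1(s)>0$. Every probability measure on $\R$ is the push forward of $\rho$ by a unique nondecreasing, right continuous map $X:I\to\R$, which we call its \emph{Lagrangian map}.

If $u$ is a weak solution and $X(t,\cdot)$ is the Lagrangian map of $u(t,\cdot)$, we also call $X$ a solution. Formally,
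\begin{equation}
\partial_tX(t,\xi)=P.V.\int_IF\big(X(t,\xi)-X(t,\eta)\big)\,d\rho(\eta).
\end{equation}
Time translates of solutions are solutions. So are the rescalings
\begin{equation}
X_\kappa(t,\xi)=\kappa X(t/\kappa^b,\xi),\qquad\kappa>0,
\end{equation}
and the Barenblatt maps $(t+\tau)^{1/b}\xi$ for $\tau\geq0$.

\begin{definition}\label{d:modulus}
Let $X,Y$ be bounded Lagrangian maps and let $\delta\geq0$. We say that $X$ has modulus $(Y,\delta)$ if
\begin{equation}
X(\xi)-X(\eta)\le Y(\xi)-Y(\eta)+\delta\qquad\text{for all }\xi\geq\eta.
\end{equation}
The least such $\delta$ is the \emph{jump} $J(X,Y)$.
\end{definition}

For example, $J(X,0)$ is the diameter of the support. If $X$ has modulus $(L\xi,\delta)$, then no hole in the support is longer than $\delta$. If $J(X,L\xi)=0$, then $X$ is $L$-Lipschitz and the support is an interval. By right continuity, $J$ is lower semicontinuous under convergence in $L^2(\rho)$.

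We approximate the flow by particles, as in \cite{BO}. Given $N\geq2$, a \emph{configuration} is a vector $x\in\R^N$ with $x_1<\dots<x_N$. We identify it with the step function equal to $x_i$ on $\{(i-1)/N\le m(\xi)<i/N\}$. Thus
\[
J(x,y)=\max_{i\geq j}\big((x_i-x_j)-(y_i-y_j)\big).
\]
Let $\bxi=(\xi_i)$ be the configuration defined by $m(\xi_i)=(i-\frac12)/N$. A \emph{particle solution} is a curve of configurations satisfying
\begin{equation}\label{e:particles}
\dot x_i=V_i(x):=\frac1N\sum_{k\neq i}F(x_i-x_k).
\end{equation}
Note that $V_i(\kappa x)=\kappa^{-a}V_i(x)$. The following facts are proved in the appendix.

\begin{proposition}\label{p:approx}
Particle solutions exist for all positive times.
\begin{enumerate}
\item Let $X_0$ be a bounded Lagrangian map. Suppose that the configurations $x^N(0)$ are uniformly bounded and converge to $X_0$ in $L^2(\rho)$. Then $x^N\to X$ in $C_{loc}([0,\infty);L^2(\rho))$, where $X$ is the unique solution with $X(0)=X_0$. For $t>0$ the map $X$ is bounded and strictly increasing in $\xi$, and it is locally Lipschitz in $t$, uniformly in $\xi$.
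\item There are numbers $e_N\to0$ such that, for every $\tau>0$, the particle solution with $x(0)=\tau^{1/b}\bxi$ satisfies
\[
|x_i(t)-(t+\tau)^{1/b}\xi_i|\le e_N(t+\tau)^{1/b}\qquad\text{for all }i\text{ and }t\geq0.
\]
\end{enumerate}
\end{proposition}

Although densities cannot be compared, moduli are preserved.

\begin{proposition}\label{p:propagation}
If $X,Y$ are two solutions, or two particle solutions with the same $N$, then $J(X(t),Y(t))$ is nonincreasing in $t$.
\end{proposition}

\begin{proof}
For particle solutions $x,y$, the function $J(x(t),y(t))$ is a maximum of finitely many smooth functions. At a time where it is differentiable, its derivative is
\[
\big(V_i(x)-V_j(x)\big)-\big(V_i(y)-V_j(y)\big)
\]
for any maximizing pair $i\geq j$. This vanishes if $i=j$. If $i>j$ it is nonpositive by Lemma \ref{l:velocity}, which is an algebraic statement independent of the rest of the paper.

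For weak solutions, start particles at any time $t_0\geq0$ from $X(t_0,\xi_i)+\xi_i/N$ and $Y(t_0,\xi_i)+\xi_i/N$. Their jump is at most $J(X(t_0),Y(t_0))$. Now let $N\to\infty$.
\end{proof}

Our aim is to show that the jump in fact drops to zero, if we let $Y$ dilate slightly.

\section{Breakthrough Argument}

Let $\eps>0$, and let $x,y$ be particle solutions on the time interval $[1,2]$ with
\begin{equation}\label{e:standing}
J(y(1),2\bxi)=0,\qquad J(x(1),y(1))<\eps.
\end{equation}
Consider continuously differentiable functions $\lambda,\delta$ on $[1,2]$ such that
\begin{equation}\label{e:family}
\lambda(1)=1,\quad1\le\lambda\le2,\qquad\delta(1)=\eps,\quad\delta>0\text{ on }[1,2),\quad\delta(2)=0.
\end{equation}
Put
\begin{equation}\label{e:zdef}
\theta(t)=1+\int_1^t\lambda(\tau)^{-b}\,d\tau\in[1,2],\qquad z(t)=\lambda(t)\,y(\theta(t)).
\end{equation}
The change of time is chosen so that, by the homogeneity of $V$,
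\begin{equation}\label{e:zeq}
\dot z_i=V_i(z)+\frac{\lambda'}\lambda z_i.
\end{equation}

We want $x(t)$ to have modulus $(z(t),\delta(t))$. At $t=1$ it does so strictly. Fix $t_1<2$, and suppose that $J(x(t),z(t))<\delta(t)$ fails somewhere on $[1,t_1]$. Let $t_0\in(1,t_1]$ be the first time at which it fails. Then $J(x(t_0),z(t_0))=\delta(t_0)>0$, so there are $i>j$ with
\begin{equation}\label{e:touch}
x_i(t_0)-x_j(t_0)=z_i(t_0)-z_j(t_0)+\delta(t_0).
\end{equation}
Before $t_0$ the left side is smaller than the right side. Comparing derivatives at $t_0$ and using \eqref{e:zeq}, we obtain
\begin{equation}\label{e:breakthrough}
\delta'(t_0)\le\big(V_i(x)-V_j(x)\big)-\big(V_i(z)-V_j(z)\big)-\frac{\lambda'}{\lambda}(z_i-z_j).
\end{equation}
We will choose $\lambda$ and $\delta$ so that \eqref{e:breakthrough} is impossible for large $N$.

\section{Velocity Estimates}

The first estimate says that every particle helps to reduce the jump at a touching pair.

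\begin{lemma}\label{l:velocity}
Let $x,z$ be configurations and let $\delta=J(x,z)$. Suppose that $i>j$ and $x_i-x_j=z_i-z_j+\delta$. Put $d_k=\max\{|z_k-z_i|,|z_k-z_j|\}$. Then
\begin{equation}\label{e:velocity}
\big(V_i(x)-V_j(x)\big)-\big(V_i(z)-V_j(z)\big)\le-\frac{ac_s\delta}N\sum_{k=1}^N(d_k+\delta)^{-b}.
\end{equation}
\end{lemma}

\begin{proof}
Let $w=x-z$ and $D=z_i-z_j$. We have $w_i-w_j=\delta$, and $w_k-w_l\le\delta$ whenever $k\geq l$. Hence
\begin{equation}\label{e:order}
w_k\geq w_j\quad\text{for }k\le i,\qquad w_k\le w_i\quad\text{for }k\geq j.
\end{equation}
On $(0,\infty)$ the function $F$ is convex and decreasing, so
\begin{equation}\label{e:convex}
F(d+e)-F(d)\le-ac_s\,e\,(d_k+\delta)^{-b}\qquad\text{for }0<d\le d_k,\ 0\le e\le\delta.
\end{equation}
We estimate the contribution of each index $k$ to $N$ times the left side of \eqref{e:velocity}.

Suppose that $k<j$. Put $S=x_j-x_k$ and $S^*=z_j-z_k$, so that $0<S\le S^*$ by \eqref{e:order}. The contribution is
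\[
\big(F(S+D+\delta)-F(S)\big)-\big(F(S^*+D)-F(S^*)\big).
\]
By convexity the first bracket increases with $S$. So the contribution is at most
\[
F(S^*+D+\delta)-F(S^*+D)=F(d_k+\delta)-F(d_k).
\]
Since $F$ is odd, the same computation applies for $k>i$, with $S=x_k-x_i$ and $S^*=z_k-z_i$. Each of $k=i$ and $k=j$ contributes exactly $F(D+\delta)-F(D)$, and there $d_k=D$.

Finally suppose that $j<k<i$. By \eqref{e:order}, the numbers $e=w_i-w_k$ and $e'=w_k-w_j$ are nonnegative, and their sum is $\delta$. The contribution is
\[
\big(F(z_i-z_k+e)-F(z_i-z_k)\big)+\big(F(z_k-z_j+e')-F(z_k-z_j)\big).
\]
In every case \eqref{e:convex} bounds the contribution by $-ac_s\delta(d_k+\delta)^{-b}$.
\end{proof}

To close the jump in finite time we need a gain that is much larger than $\delta$ when the touching points are close. It comes from the nearby particles. There are enough of them even at the edge, because the exponent $1+\sigma$ in \eqref{e:mass} is smaller than $b=1+2\sigma$.

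\begin{lemma}\label{l:gain}
There is $c_2=c_2(s)>0$ with the following property. For each $r_1\in(0,1]$ there is $N_1=N_1(s,r_1)$ such that, if $N\geq N_1$, if $z=z(t)$ is as in \eqref{e:standing}--\eqref{e:zdef}, and if $r\in[r_1,1]$, $0<z_i-z_j\le r$ and $0\le\delta\le r$, then
\[
\frac{ac_s}N\sum_{k=1}^N(d_k+\delta)^{-b}\geq c_2r^{-\sigma}.
\]
\end{lemma}

\begin{proof}
Let $\bar y$ be the particle solution with $\bar y(1)=2\bxi$. By \eqref{e:standing} and Proposition \ref{p:propagation}, $J(y(t),\bar y(t))=0$ on $[1,2]$. By Proposition \ref{p:approx}, $\bar y_k(t)$ is within $3e_N$ of $(t-1+2^b)^{1/b}\xi_k$, and $(t-1+2^b)^{1/b}\le3$. As $\lambda\le2$, this gives
\[
|z_k-z_j|\le6|\xi_k-\xi_j|+12e_N.
\]
Choose $N_1$ so that $12e_N\le r_1$ and $1/N\le\frac12c_1r_1^{1+\sigma}$ for all $N\geq N_1$. By \eqref{e:mass}, at least $\frac12c_1r^{1+\sigma}N$ indices $k$ satisfy $|\xi_k-\xi_j|\le r$. For each of them $d_k+\delta\le9r$. Since $1+\sigma-b=-\sigma$, the lemma follows.
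\end{proof}

\section{Construction of the Modulus}

For a constant $A\geq1$ to be chosen, and for $0<\eps\le1/A$, define
\begin{equation}\label{e:choice}
\lambda(t)=1+A\eps(t-1),\qquad\delta(t)=\eps(2-t)^{1/(1-\beta)}.
\end{equation}
These functions satisfy \eqref{e:family}.

\begin{proposition}\label{p:particleclosing}
There is $A=A(s)\geq1$ such that the following holds. Let $0<\eps\le1/A$ and $1<t_1<2$, and let $N$ be large enough in terms of $s$ and $t_1$. If $x,y$ satisfy \eqref{e:standing}, then $J(x(t),z(t))<\delta(t)$ for $1\le t\le t_1$.
\end{proposition}

\begin{proof}
Otherwise we have \eqref{e:touch} and \eqref{e:breakthrough} at some time $t_0\le t_1$. Write $\delta=\delta(t_0)$, and introduce the length
\[
r=\Big(\frac\delta{A\eps}\Big)^\beta,\qquad\text{so that}\qquad\delta=A\eps\,r^{1+\sigma}.
\]
Then $\delta\le r\le1$. Moreover $r\geq r_1:=A^{-\beta}(2-t_1)^{\beta/(1-\beta)}$, and we take $N\geq N_1(s,r_1)$.

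We bound the right side of \eqref{e:breakthrough}. The velocity difference is nonpositive by Lemma \ref{l:velocity}, and $\lambda'/\lambda\geq A\eps/2$. So if $z_i-z_j\geq r$, the right side is at most $-\frac12A\eps r$. If $z_i-z_j\le r$, Lemmas \ref{l:velocity} and \ref{l:gain} show that it is at most $-c_2\delta r^{-\sigma}=-c_2A\eps r$. With $c_3=\min\{c_2,\frac12\}$ we conclude that
\[
\delta'(t_0)\le-c_3A\eps r.
\]
On the other hand, \eqref{e:choice} gives
\[
\delta'(t_0)=-\frac\eps{1-\beta}\Big(\frac\delta\eps\Big)^\beta=-\frac{A^{\beta-1}}{1-\beta}\,A\eps r.
\]
As $\beta<1$, we can fix $A\geq1$ with $A^{\beta-1}<c_3(1-\beta)$. This is a contradiction.
\end{proof}

\section{Lipschitz Bounds by Approximation}

From now on $A$ is the constant of Proposition \ref{p:particleclosing}. We first pass to weak solutions.

\begin{proposition}\label{p:closing}
Let $X,Y$ be solutions such that $Y(1,\cdot)$ is $2$-Lipschitz and $J(X(1),Y(1))<\eps\le1/A$. Then
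\begin{equation}
J\big(X(2),(1+A\eps)Y(\theta_\eps)\big)=0,\qquad\text{where }\ \theta_\eps=1+\int_0^1(1+A\eps\tau)^{-b}\,d\tau.
\end{equation}
\end{proposition}

\begin{proof}
The particle solutions with $x_i(1)=X(1,\xi_i)$ and $y_i(1)=Y(1,\xi_i)$ satisfy \eqref{e:standing}. Fix $t_1<2$ and let $N\to\infty$ in Proposition \ref{p:particleclosing}. By Proposition \ref{p:approx},
\[
J\big(X(t_1),\lambda(t_1)Y(\theta(t_1))\big)\le\delta(t_1).
\]
Now let $t_1\to2$, and use the lower semicontinuity of $J$.
\end{proof}

In the rest of the paper $X$ is the solution of Theorem \ref{t:main}, so that $J(X(0),0)\le R$. We set
\begin{equation}
T=4(4AR)^b,\qquad R_t=(2/t)^{1/b}R.
\end{equation}
Note that $AR_t\le\frac14$ for $t\geq T/2$. The rescaling with $\kappa=(2/t)^{1/b}$ moves the time $t$ to the time $2$, and replaces $R$ by $R_t$. For fixed labels $\xi>\eta$ we write
\[
g(t)=X(t,\xi)-X(t,\eta).
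\]
This function is positive and locally Lipschitz on $(0,\infty)$. Two of the bounds we need are consequences of propagation alone.

\begin{lemma}\label{l:onesided}
For all $t>0$ we have $g(t)\geq t^{1/b}(\xi-\eta)$. The function $t^{-1/b}g(t)$ is nonincreasing.
\end{lemma}

\begin{proof}
We have $J(0,X(0))=0$, and $J(X(0),\kappa X(0))=0$ for $\kappa\geq1$. By Proposition \ref{p:propagation}, $J(t^{1/b}\xi,X(t))=0$ and $J(X(t),X_\kappa(t))=0$. The second identity says that $g(t)\le\kappa g(t/\kappa^b)$.
\end{proof}

The opposite bounds require Proposition \ref{p:closing}. Its first application closes the holes.

\begin{lemma}\label{l:lipschitz}
For $t\geq T/2$ we have $g(t)\le(1+2AR_t)\,t^{1/b}(\xi-\eta)$.
\end{lemma}

\begin{proof}
After rescaling we may assume that $t=2$ and $R_t=R$. Let $Y$ be the Barenblatt map with $Y(0)=0$. By Proposition \ref{p:propagation}, $J(X(1),Y(1))\le R$. Apply Proposition \ref{p:closing} with $\eps=2R$, and note that $\theta_\eps\le2$.
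\end{proof}

Its second application bounds the rate of compression.

\begin{proposition}\label{p:lagrangian}
For $t\geq T$ we have
\begin{equation}\label{e:bilip}
t^{1/b}\le\frac{g(t)}{\xi-\eta}\le(t+T)^{1/b},
\end{equation}
and for almost every $t\geq T$,
\begin{equation}\label{e:riccati}
\frac1{b(t+T)}\le\frac{g'(t)}{g(t)}\le\frac1{bt}.
\end{equation}
\end{proposition}

\begin{proof}
Let $t\geq T$ be a point at which $g$ is differentiable. We first show that
\begin{equation}\label{e:half}
g'(t)\geq\frac{g(t)}{2bt}.
\end{equation}
After rescaling we may assume that $t=2$ and $AR\le\frac14$. By Lemma \ref{l:lipschitz}, $X(1,\cdot)$ is then $2$-Lipschitz. For $\kappa>1$, Proposition \ref{p:propagation} gives
\[
J(X_\kappa(1),X(1))\le J(\kappa X(0),X(0))\le(\kappa-1)R.
\]
For $\kappa$ close to $1$ we can therefore apply Proposition \ref{p:closing} to the pair $(X_\kappa,X)$, with $\eps=2(\kappa-1)R$. This yields
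\[
\kappa\,g(2/\kappa^b)\le(1+A\eps)\,g(\theta_\eps),\qquad\theta_\eps=2-\tfrac12bA\eps+O(\eps^2).
\]
Both sides equal $g(2)$ at $\kappa=1$. Comparing their right derivatives there, we get
\[
g(2)-2bg'(2)\le2AR\,g(2)-bAR\,g'(2).
\]
Hence $\frac12g(2)\le b(2-AR)g'(2)$, which implies \eqref{e:half}.

Next we improve the constant. Let $h>0$ and $\kappa=(1+h/T)^{1/(2b)}$. Integrating \eqref{e:half}, for all pairs $\xi>\eta$, gives $J(\kappa X(T),X(T+h))=0$. By Proposition \ref{p:propagation},
\[
\kappa\,g\big(T+(t-T)\kappa^{-b}\big)\le g(t+h)\qquad\text{for }t>T.
\]
Again there is equality at $h=0$. If $g$ is differentiable at $t$, comparing derivatives in $h$ gives
\[
g(t)-b(t-T)g'(t)\le2bT\,g'(t).
\]
This is the lower bound in \eqref{e:riccati}. The upper bound in \eqref{e:riccati} and the lower bound in \eqref{e:bilip} are Lemma \ref{l:onesided}. Finally, $(t+T)^{-1/b}g(t)$ is nondecreasing for $t\geq T$, and it tends to $\xi-\eta$ by Lemmas \ref{l:onesided} and \ref{l:lipschitz}. This proves the upper bound in \eqref{e:bilip}.
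\end{proof}

For $t\geq T$, the map $X(t,\cdot)$ thus extends to a bi-Lipschitz map of $[-\ell,\ell]$ onto an interval $[x_-(t),x_+(t)]$, and
\begin{equation}\label{e:density}
u(t,X(t,\xi))=\frac{\rho(\xi)}{\partial_\xi X(t,\xi)}\qquad\text{for a.e. }\xi.
\end{equation}
By \eqref{e:riccati}, $X$ is locally Lipschitz in time with values in the Lipschitz functions. Since $\partial_tX=v(t,X)$ (see the appendix), for almost every $t>T$ the velocity is Lipschitz on $[x_-,x_+]$ and
\begin{equation}\label{e:vx}
\frac1{b(t+T)}\le\partial_xv\le\frac1{bt}\qquad\text{a.e. in }(x_-,x_+).
\end{equation}

\section{Smoothness up to the Free Boundary}

In this section constants may depend on the solution and on a compact subinterval of $(T,\infty)$. For a function $\phi$ of one variable, $[\phi]$ denotes the increment $\phi(\xi)-\phi(\eta)$ between the two variables of integration. For $\gamma>0$, $C^\gamma$ means $C^{k,\gamma-k}$, where $k$ is the integer with $k<\gamma\le k+1$.

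We begin with regularity in time, in a weak norm.

\begin{lemma}\label{l:time}
$X\in C^\infty((T,\infty);L^2(\rho))$.
\end{lemma}

\begin{proof}
Put $\nabla\phi=[\phi]/(\xi-\eta)$ and $d\nu=\frac12c_s|\xi-\eta|^{1-a}d\rho(\xi)d\rho(\eta)$. The measure $\nu$ is finite because $a<2$. Let $\mathcal V\subset L^2(\rho)$ be the closure of the Lipschitz functions in the Hilbert norm $(\|\phi\|_\rho^2+\|\nabla\phi\|^2_\nu)^{1/2}$.

Let $D=\nabla X$ and $G(D)=D^{-a}$. By Proposition \ref{p:lagrangian}, the functions $D$, $1/D$ and $\partial_tD$ are bounded, locally in time. In particular $G'(D)\le-c<0$. Taking $\psi=\phi\circ X^{-1}$ in \eqref{e:weak}, we get
\begin{equation}\label{e:abstract}
\langle\partial_tX,\phi\rangle_\rho=\langle G(D),\nabla\phi\rangle_\nu\qquad\text{for all }\phi\in\mathcal V.
\end{equation}

We show by induction that $X\in H^k_{loc}((T,\infty);\mathcal V)$ for every $k$. This is known for $k=1$. Assume it for some $k\geq1$, and let $w=\partial_t^kX$. By the chain rule,
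\[
B:=\partial_t^kG(D)=G'(D)\nabla w+Q.
\]
Here $Q$ and $\partial_tQ$ are linear combinations of terms
\[
G^{(j)}(D)\prod_{i=1}^j\partial_t^{n_i}(\partial_tD),\qquad j\geq2,\quad n_1+\dots+n_j\le k-1.
\]
On a compact time interval, the Gagliardo--Nirenberg--Moser inequality states that
\[
\Big\|\prod_{i=1}^j\partial_t^{n_i}f\Big\|_{L^2}\le C\|f\|_{L^\infty}^{j-1}\|f\|_{H^{k-1}}\qquad\text{if }n_1+\dots+n_j\le k-1.
\]
Apply it to $f=\partial_tD(\cdot,\xi,\eta)$, square, and integrate in $\nu$. This shows that $Q\in H^1_{loc}((T,\infty);L^2(\nu))$, and hence that $B\in L^2_{loc}((T,\infty);L^2(\nu))$. Differentiating \eqref{e:abstract} gives
\begin{equation}\label{e:wk}
\frac d{dt}\langle w,\phi\rangle_\rho=\langle B,\nabla\phi\rangle_\nu\qquad\text{for all }\phi\in\mathcal V.
\end{equation}

Write $f^h(t)=(f(t+h)-f(t))/h$ and $\bar B_h(t)=\frac1h\int_t^{t+h}B$. We have
\[
B^h=G'(D(t+h))\nabla w^h+E_h,\qquad E_h=\big(G'(D)\big)^h\,\nabla w+Q^h.
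\]
Both $E_h$ and $\bar B_h$ are bounded in $L^2_{loc}((T,\infty);L^2(\nu))$, uniformly for small $h$. Integrating \eqref{e:wk} over $(t,t+h)$ and taking $\phi=w^h(t)$, we find
\begin{equation}\label{e:wh}
\|w^h\|_\rho^2\le\|\bar B_h\|_\nu\|\nabla w^h\|_\nu.
\end{equation}
Since $w^h\in L^2_{loc}(\mathcal V)$ and $\partial_tw^h\in L^2_{loc}(\mathcal V^*)$, we also have the energy identity
\[
\frac12\frac d{dt}\|w^h\|^2_\rho=\langle B^h,\nabla w^h\rangle_\nu.
\]
Multiply it by $\zeta(t)^2$, where $0\le\zeta\in C_c^\infty((T,\infty))$, integrate, and use \eqref{e:wh}. The result is
\[
c\int\zeta^2\|\nabla w^h\|_\nu^2\,dt\le\int\big(\zeta\|E_h\|_\nu+|\zeta'|\,\|\bar B_h\|_\nu\big)\,\zeta\|\nabla w^h\|_\nu\,dt.
\]
So $\nabla w^h$ is bounded in $L^2_{loc}(L^2(\nu))$. By \eqref{e:wh}, $w^h$ is then bounded in $L^2_{loc}(\mathcal V)$. Hence $w\in H^1_{loc}((T,\infty);\mathcal V)$, which completes the induction.
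\end{proof}

With all time derivatives available, interpolation costs an arbitrarily small amount of regularity in space.

\begin{lemma}\label{l:interp}
Let $\gamma>0$, and suppose that $\|X(t)\|_{C^{1+\gamma}}$ is locally bounded for $t>T$. Then $X\in C^\infty((T,\infty);C^{1+\gamma'}([-\ell,\ell]))$ for every $\gamma'\in(0,\gamma)$.
\end{lemma}

\begin{proof}
By \eqref{e:mass} and interpolation between H\"older spaces, there is $\vartheta>0$ such that
\[
\|f\|_{C^{1+\gamma'}}\le C\|f\|_{L^2(\rho)}^\vartheta\|f\|_{C^{1+\gamma}}^{1-\vartheta}.
\]
Apply this to the $n$-th order finite difference $\Delta_h^nX$ in time. By Lemma \ref{l:time},
\[
\|\Delta^n_hX\|_{C^{1+\gamma'}}\le C_n|h|^{n\vartheta}.
\]
By the characterization of H\"older--Zygmund spaces through finite differences, $X$ has $k$ continuous time derivatives in $C^{1+\gamma'}$ for every $k<n\vartheta$. Here $n$ is arbitrary.
\end{proof}

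For regularity in space, we show that $u(t,\cdot)$ solves a linear Dirichlet problem.

\begin{lemma}\label{l:dirichlet}
For almost every $t>T$, we have $v=F*u$ in $(x_-,x_+)$, and $u(t,\cdot)$ is the finite energy solution of
\begin{equation}\label{e:dirichlet}
(-\Delta)^\sigma u=\partial_xv\ \text{ in }(x_-,x_+),\qquad u=0\ \text{ outside }(x_-,x_+).
\end{equation}
\end{lemma}

\begin{proof}
Fix a time at which \eqref{e:weak} and \eqref{e:vx} hold. To divide \eqref{e:weak} by $u$, we first need some differentiability of $u$.

Let $P=X(t,\cdot)\circ m^{-1}$, which is locally bi-Lipschitz on $(0,1)$ and has a Lipschitz inverse. Let $r>0$ be small. For Lipschitz $\phi$ supported in $(2r,1-2r)$, \eqref{e:weak} with $\psi=\phi\circ P^{-1}$ reads
\begin{equation}\label{e:local}
\frac12\iint_{|q-q'|<r}F([P])\,[\phi]\,dq\,dq'=\int f\phi\,dq,
\end{equation}
where
\[
f(q)=v(P(q))-\int_{|q'-q|>r}F\big(P(q)-P(q')\big)\,dq'.
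\]
The function $f$ is Lipschitz on $[2r,1-2r]$.

For $|h|<r$ put $w=(P(\cdot+h)-P)/h$. On $[2r,1-2r]$ it is bounded uniformly in $h$. Taking difference quotients in \eqref{e:local}, we get for $\phi$ supported in $(3r,1-3r)$ that
\[
\Big|\iint_{|q-q'|<r}K_h(q,q')\,[w]\,[\phi]\,dq\,dq'\Big|\le C\|\phi\|_{L^1},
\]
with a kernel $K_h$ comparable to $|q-q'|^{-1-2\sigma}$ uniformly in $h$. Choose $\phi=\zeta^2w$ for a smooth cutoff $\zeta$, and use the identity
\[
[w]\,[\zeta^2w]=[\zeta w]^2-w(q)w(q')[\zeta]^2.
\]
This bounds $\zeta w$ in $H^\sigma$, so $P'\in H^\sigma_{loc}(0,1)$. Since $u\circ P=1/P'$, it follows that $u\in H^\sigma_{loc}(x_-,x_+)$.

Now $a-\sigma<1$, so the truncated integrals
\[
\int_\eps^\infty F(z)\big(u(x-z)-u(x+z)\big)\,dz
\]
converge to $F*u$ in $L^2_{loc}(x_-,x_+)$. For $\psi\in C_c^\infty(x_-,x_+)$, the right side of \eqref{e:weak} is therefore $\int\psi\,(F*u)\,u$. As $u>0$ in $(x_-,x_+)$, we conclude that $v=F*u$ there. Differentiating gives \eqref{e:dirichlet} in the sense of distributions.

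It remains to identify $u$ with the finite energy solution $\tilde u$. Let $d$ be the distance to $\{x_-,x_+\}$. We have $u\le Cd^\sigma$ by \eqref{e:bilip} and \eqref{e:density}, and $|\tilde u|\le Cd^\sigma$ by comparison with \eqref{e:getoor}. The mollification of $u-\tilde u$ at scale $\eps$ is smooth, is $\sigma$-harmonic in $(x_-+\eps,x_+-\eps)$, and is $O(\eps^\sigma)$ outside this interval. By the maximum principle it is $O(\eps^\sigma)$ everywhere. Hence $u=\tilde u$.
\end{proof}

We use the following case of Grubb's boundary regularity theory \cite{Gr}. For bounded right sides see also \cite{RS}.

\begin{theorem}[\cite{Gr}]\label{t:grubb}
Let $w$ be the finite energy solution of $(-\Delta)^\sigma w=f$ in $(-1,1)$, with $w=0$ outside $(-1,1)$. Let $W=w/(1-x^2)^\sigma$. Then, with all norms taken on $[-1,1]$,
\[
\|W\|_{C^{\gamma'}}\le C\|f\|_{L^\infty}\quad\text{for }0<\gamma'<\sigma,\qquad\|W\|_{C^{\gamma'}}\le C\|f\|_{C^\gamma}\quad\text{for }\gamma>0,\ 0<\gamma'<\gamma+\sigma.
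\]
\end{theorem}

The last lemma returns from the density to the Lagrangian map with no loss.

\begin{lemma}\label{l:return}
Fix $t>T$ and define $H$ by \eqref{e:Hdef}. Suppose that $H\in C^\gamma([x_-,x_+])$ and $H\geq c>0$. Then $X(t,\cdot)\in C^{1+\gamma}([-\ell,\ell])$, with a bound depending only on $s$, $\gamma$, $c$, $x_\pm$ and $\|H\|_{C^\gamma}$, locally uniformly in these quantities.
\end{lemma}

\begin{proof}
By symmetry it suffices to work away from the right endpoint. There we have $u=(x-x_-)^\sigma\tilde H$, with $\tilde H\in C^\gamma$ positive. The distribution function of $u$ is $M=(x-x_-)^{1+\sigma}K$, where
\[
K(x)=\int_0^1\tau^\sigma\tilde H\big(x_-+\tau(x-x_-)\big)\,d\tau
\]
is also positive and of class $C^\gamma$. Since $(M^\beta)'=\beta K^{\beta-1}\tilde H$, the function $M^\beta$ is a $C^{1+\gamma}$ diffeomorphism up to $x_-$. For the same reason, $m^\beta$ is a $C^\infty$ diffeomorphism up to $-\ell$. Finally, $X=(M^\beta)^{-1}\circ m^\beta$.
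\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

\begin{proof}
Taking $\psi=1$ in \eqref{e:weak} shows that the mean of $u$ stays zero. Hence
\[
x_\pm(t)=\int_I\big(X(t,\pm\ell)-X(t,\eta)\big)\,d\rho(\eta),
\]
and \eqref{e:bilip} gives the bounds on $x_\pm$ in \eqref{e:mainbounds}. By Lemma \ref{l:dirichlet}, \eqref{e:vx}, and comparison with \eqref{e:getoor}, the bounds on $H$ in \eqref{e:mainbounds} hold for almost every $t>T$.

We claim that $\|X(t)\|_{C^{1+\gamma}}$ is locally bounded in $t>T$ for each $\gamma=n\sigma/2$, $n\geq1$. Since $X$ is continuous in time, it suffices to prove a locally uniform bound for almost every $t$.

For $n=1$, \eqref{e:vx} and Theorem \ref{t:grubb}, after an affine change of variable, bound $H$ in $C^{\sigma/2}$. Lemma \ref{l:return} then gives the claim.

Suppose that the claim holds for $\gamma$, and let $\gamma'=\gamma-\sigma/4$. By Lemma \ref{l:interp}, $\partial_t\partial_\xi X$ is bounded in $C^{\gamma'}$, locally in time. So is
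\[
\partial_xv=\frac{\partial_t\partial_\xi X}{\partial_\xi X}\circ X^{-1}.
\]
Since $\gamma+\sigma/2<\gamma'+\sigma$, Theorem \ref{t:grubb} bounds $H$ in $C^{\gamma+\sigma/2}$. Lemma \ref{l:return} now gives the claim for $\gamma+\sigma/2$.

By the claim and Lemma \ref{l:interp}, $X\in C^\infty((T,\infty)\times[-\ell,\ell])$, with $\partial_\xi X>0$. It follows that $x_\pm=X(\cdot,\pm\ell)$ and $v=\partial_tX\circ X^{-1}$ are smooth, and that $x_\pm'=v(t,x_\pm)$. The quotients $(X-x_-)/(\xi+\ell)$ and $(x_+-X)/(\ell-\xi)$ are smooth and positive on $[-\ell,\ell]$. By \eqref{e:density}, $H$ is therefore smooth up to the free boundary.

In particular $u(t,\cdot)\in C^\sigma(\R)$, and since $\sigma>a-1$, the function $F*u$ is continuous in $(t,x)$. So the identity $v=F*u$ on $[x_-,x_+]$ and the bounds \eqref{e:mainbounds} and \eqref{e:vx} extend to every $t>T$. The theorem holds with $C(s)=4(4A)^b$.
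\end{proof}

\appendix
\section{Weak Solutions}

We record here the notion of solution and prove Proposition \ref{p:approx}. Uniqueness on the line and convergence of particle systems are known in closely related settings \cite{BKM,CFP,BO}. We include proofs in the form that we need. Let $W_2$ be the quadratic Wasserstein distance, which equals the $L^2(\rho)$ distance between Lagrangian maps.

\begin{definition}\label{d:weak}
A weak solution of \eqref{e:main} with initial datum $\mu_0$ is a family of probability densities $u(t,\cdot)$, $t>0$, with finite second moments, such that:
\begin{enumerate}
\item $u\in L^\infty_{loc}((0,\infty);L^\infty(\R))$, and $u(t)$ is continuous in $W_2$ and tends to $\mu_0$ in $W_2$ as $t\to0$;
\item $\partial_tu+\partial_x(uv)=0$ in distributions, for some $v$ with $\int uv^2dx\in L^1_{loc}(0,\infty)$;
\item for almost every $t$ and every Lipschitz function $\psi$,
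\begin{equation}\label{e:weak}
\int\psi\,v\,u\,dx=\frac12\iint\big(\psi(x)-\psi(y)\big)F(x-y)\,u(x)u(y)\,dx\,dy.
\end{equation}
\end{enumerate}
\end{definition}

Identity \eqref{e:weak} is the symmetrized form of \eqref{e:darcy}. Its right side converges absolutely, since $u$ is bounded and $a<2$. The Barenblatt solution satisfies the definition, because \eqref{e:getoor} gives $F*\rho(\xi)=\xi/b$ on $[-\ell,\ell]$.

By \cite[Theorem 8.3.1]{AGS}, a solution of the continuity equation as in condition 2 is locally absolutely continuous in $W_2$, with metric speed at most $\|v\|_{L^2(u)}$. So its Lagrangian map lies in $H^1_{loc}((0,\infty);L^2(\rho))$. Differentiating $\int\varphi(X)\,d\rho$ for test functions $\varphi$, and using that $X(t,\cdot)$ is injective, we see that $\partial_tX=v(t,X)$.

\begin{lemma}\label{l:unique}
There is at most one weak solution with a given initial datum.
\end{lemma}

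\begin{proof}
Let $X,\tilde X$ be the Lagrangian maps of two weak solutions, and fix a time at which the identities above hold for both. The distribution function $M$ of $u$ is Lipschitz, and $M\circ X=m$. Let $\zeta$ be Lipschitz and nondecreasing on $[0,1]$, and put $Z=\zeta\circ m$. Then \eqref{e:weak} with $\psi(x)=\zeta(M(x))-x$ gives
\[
\langle\partial_tX,Z-X\rangle_\rho=\frac12\iint F([X])\big([Z]-[X]\big)\,d\rho\,d\rho.
\]
Let $Z\to\tilde X$ in $L^2(\rho)$ and almost everywhere. Since $F([X])[Z]\geq0$ and $F([X])[X]$ is integrable, Fatou's lemma gives
\[
\langle\partial_tX,\tilde X-X\rangle_\rho\geq\frac12\iint F([X])\big([\tilde X]-[X]\big)\,d\rho\,d\rho.
\]
Add the same inequality with the roles exchanged. The increments $[X]$ and $[\tilde X]$ have the same sign, and $F$ decreases on each half line. Therefore
\[
\frac d{dt}\|X-\tilde X\|^2_\rho\le\iint\big(F([X])-F([\tilde X])\big)\big([X]-[\tilde X]\big)\,d\rho\,d\rho\le0.\qedhere
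\]
\end{proof}

Next we check that the Barenblatt solution nearly solves the particle system, uniformly up to the edge.

\begin{lemma}\label{l:quadrature}
As $N\to\infty$, $e_N:=\max_i|bV_i(\bxi)-\xi_i|\to0$.
\end{lemma}

\begin{proof}
Let $\Xi=m^{-1}$. For $q\in(0,1)$ and $d=\min\{q,1-q\}$, the derivative $\Xi'(q)$ is comparable to $d^{\beta-1}$, and $|\Xi''(q)|\le Cd^{\beta-2}$. For $h>0$ put
\[
f_q(h)=F\big(\Xi(q)-\Xi(q-h)\big)+F\big(\Xi(q)-\Xi(q+h)\big),
\]
omitting a term if $q\mp h\notin(0,1)$. We claim that $|f_q(h)|\le Ch^{-a\beta}$. For $h\geq d/2$ this follows from $|\Xi(q\pm h)-\Xi(q)|\geq ch^\beta$. For $h<d/2$, the mean value theorem gives
\[
|f_q(h)|\le C(hd^{\beta-1})^{-b}h^2d^{\beta-2}=Ch^{-a\beta}(h/d)^{1-a+a\beta},
\]
and $1-a+a\beta=(2-a)(1+a)/(2+a)>0$. Note also that $a\beta=2a/(2+a)<1$.

With $q=m(\xi_i)$ we have
\[
V_i(\bxi)=\frac1N\sum_{l\geq1}f_q(l/N),\qquad\frac{\xi_i}b=F*\rho(\xi_i)=\int_0^1f_q(h)\,dh.
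\]
The two ways of taking the principal value agree in the last identity, because the truncations at distance $h$ differ by $O(h^{2-a})$ for fixed $q$. The range $h\le\eps$ contributes at most $C\eps^{1-a\beta}$ to the sum and to the integral. For $h\geq\eps$, each term of $f_q$ is monotone and bounded by $C\eps^{-a}$, so the error of the Riemann sum is at most $C\eps^{-a}/N$. Both bounds are uniform in $i$. Let $N\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:approx}]
\emph{Separation.} Let $x$ be a particle solution, and let $\omega/N$ be its smallest gap, attained between $j$ and $j+1$. The configuration $y_k=\omega k/N$ has $J(y,x)=0$, with equality at the pair $(j+1,j)$. By Lemma \ref{l:velocity},
\[
V_{j+1}(x)-V_j(x)\geq V_{j+1}(y)-V_j(y)=\frac1N\Big(F\big(\tfrac{\omega j}N\big)+F\big(\tfrac{\omega(N-j)}N\big)\Big)\geq\frac2NF(\omega).
\]
So $\omega'\geq2c_s\omega^{-a}$ for almost every $t$. Particles never collide, the solution is global, and
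\begin{equation}\label{e:separation}
x_i(t)-x_j(t)\geq c\,t^{1/b}\,\frac{i-j}N\qquad\text{for }i>j.
\end{equation}

\emph{Stability.} If $x_i-y_i$ is the largest coordinate of $x-y$, then $V_i(x)\le V_i(y)$, as one sees term by term. Hence, for every continuously differentiable curve of configurations $y$,
\begin{equation}\label{e:stability}
\frac d{dt}\max_i|x_i-y_i|\le\max_i|\dot y_i-V_i(y)|.
\end{equation}
With $y=(t+\tau)^{1/b}\bxi$, the right side equals $e_N\frac d{dt}(t+\tau)^{1/b}$. This proves the second statement of the proposition.

Now let $|x_i(0)|\le R_0$ for all $i$. Letting $\tau\to0$ in the same estimate gives $|x_i(t)|\le R_0+Ct^{1/b}$. Next apply \eqref{e:stability} to the particle solution $y=\kappa x(t/\kappa^b)$, and let $\kappa\to1$. This gives $|x_i-bt\dot x_i|\le R_0$. So positions are bounded on bounded time intervals, and velocities are bounded on compact subsets of $(0,\infty)$, uniformly in $N$. For $t\le1$, symmetrizing the sum and using \eqref{e:separation}, we also have
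\[
\frac d{dt}\|x(t)-x(0)\|_\rho^2\le\frac{c_s}{N^2}\sum_{i\neq k}|x_i-x_k|^{1-a}\le C(R_0)\big(1+t^{(1-a)/b}\big).
\]
The right side is integrable at $t=0$.

\emph{Convergence.} By these bounds and the theorems of Helly and Arzel\`a--Ascoli, a subsequence of $x^N$ converges in $C_{loc}([0,\infty);L^2(\rho))$ to some $X$ with $X(0)=X_0$. The limit is bounded on bounded time intervals, and locally Lipschitz in $t>0$ uniformly in $\xi$. By \eqref{e:separation}, $X(t,\cdot)$ is strictly increasing, and it pushes $\rho$ forward to a density $u\le Ct^{-1/b}$. Define $v$ by $v(t,X)=\partial_tX$. Then conditions 1 and 2 of Definition \ref{d:weak} hold.

For $\varphi\in C^2(\R)$,
\[
\frac d{dt}\,\frac1N\sum_i\varphi(x_i)=\frac1{2N^2}\sum_{i\neq k}\big(\varphi'(x_i)-\varphi'(x_k)\big)F(x_i-x_k).
\]
On compact subsets of $\{t>0\}$, \eqref{e:separation} shows that the pairs with $|i-k|\le\eps N$ contribute at most $C(\eps+\eps^{2-a})$. The remaining terms are uniformly bounded, so we may pass to the limit. This gives \eqref{e:weak} for almost every $t$ and for $\psi=\varphi'$ in a countable dense family. It extends to all Lipschitz $\psi$ by dominated convergence. Thus $u$ is a weak solution, and by Lemma \ref{l:unique} the whole sequence converges.
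\end{proof}

\end{document}
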